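\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, margin = 2.54cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\begin{document}

\title{Large-Field Asymptotics and Bounds for the Fermion\\Determinant of Four-Dimensional Electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large-field behavior of the renormalized Euclidean determinant of $i\gamma\cdot(p - gA) + m$ on $\R^4$. Here $m > 0$, and $A$ is an arbitrary abelian potential of Schwartz class, with field $F = (E, B)$. As $g \to \infty$, the logarithm of the determinant equals the integral of the Euler-Heisenberg Lagrangian up to $o(g^2)$. Its leading term is $(24\pi^2)^{-1}g^2\ln g\int(E^2 + B^2 - 3|E\cdot B|)$, which can have either sign even when there are no zero modes. We also prove that, for every field, the logarithm differs from its quadratic part by at most a universal constant times $\int|F|^2\ln(1 + |F|/m^2)$. As consequences, the determinant is not integrable with respect to nondegenerate Gaussian measures, and the Pauli-Villars regulated action is bounded below exactly up to the Landau pole. The starting point is the method by which Bley and Fournais remove the spin and the magnetic field from fractional Pauli operators.
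\end{abstract}

\section{Introduction}
\subsection{Brief Review of the Fermion Determinant}
When the electron field is integrated out of Euclidean quantum electrodynamics, the Gaussian measure of the photon field is multiplied by the determinant of a Dirac operator. Whether the product can be normalized depends on the size of this determinant at large fields.

Let $\gamma_1, \ldots, \gamma_4$ be Hermitian $4\times4$ matrices with $\gamma_\mu\gamma_\nu + \gamma_\nu\gamma_\mu = 2\delta_{\mu\nu}$. For $A$ in the Schwartz space $\mathcal{S} = \mathcal{S}(\R^4; \R^4)$ we set $p_A = -i\nabla - A$ and $D_A = \gamma\cdot p_A$. The field $F_{\mu\nu} = \partial_\mu A_\nu - \partial_\nu A_\mu$ has electric part $E = (F_{14}, F_{24}, F_{34})$ and magnetic part $B = (F_{23}, F_{31}, F_{12})$, and we write $|F|^2 = E^2 + B^2$. The square of $D_A$ is the four-dimensional Pauli operator
\begin{gather}
D_A^2 = p_A^2 - W, \qquad W = -i\sum_{\mu < \nu}F_{\mu\nu}\gamma_\mu\gamma_\nu.
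\label{pauli}
\end{gather}
With $\tr$ denoting the trace on $\C^4$, let
\begin{gather}
\rho_A(x, t) = \tr e^{-tD_A^2}(x, x), \qquad Z_A(t) = \int_{\R^4}\left(\rho_A(x, t) - \frac{1}{4\pi^2t^2}\right)dx.
\end{gather}
Following Schwinger \cite{Sch}, the renormalized determinant of $iD_A + m$ is $e^{\Gamma_m(A)}$, where
\begin{gather}
\Gamma_m(A) = \frac12\int_0^\infty\left(\frac{\|F\|_2^2}{12\pi^2} - Z_A(t)\right)e^{-tm^2}\,\frac{dt}{t}.
\label{gamma}
\end{gather}
The first term in the parentheses is the charge renormalization. The part of $\Gamma_m$ that is quadratic in $A$ is the vacuum polarization
\begin{gather}
\Pi_m(A) = \frac{1}{4\pi^2}\int_{\R^4}|\widehat{F}(\xi)|^2\int_0^1z(1 - z)\ln\left(1 + \frac{z(1 - z)\xi^2}{m^2}\right)dz\,d\xi,
\label{pi}
\end{gather}
where the Fourier transform is unitary.

For a constant field $G$ everything can be computed. After a rotation, the only nonzero components of $G$ are $G_{12} = a$ and $G_{34} = b$, so that $|G|^2 = a^2 + b^2$ and $E\cdot B = ab$. The density $\rho_A$ is then
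\begin{gather}
k(G, t) = \frac{ab\coth(at)\coth(bt)}{4\pi^2},
\end{gather}
and \eqref{gamma}, taken per unit volume, is the Euclidean form of the Lagrangian of Heisenberg and Euler \cite{HE},
\begin{gather}
\mathcal{L}_m(G) = \frac12\int_0^\infty\phi(G, t)e^{-tm^2}\,\frac{dt}{t}, \qquad \phi(G, t) = \frac{|G|^2}{12\pi^2} + \frac{1}{4\pi^2t^2} - k(G, t).
\label{EH}
\end{gather}

Much less is known for general fields. In two and three dimensions the determinant is at most 1, by the inequality of Brydges, Fr\"ohlich and Seiler \cite{BFS, Se}. In four dimensions charge renormalization destroys this inequality. Trace ideal methods \cite{Se} give only $\Gamma_m(gA) \leq Cg^{4 + \varepsilon}$ for large $g$, which is far above the Maxwell action.

\subsection{Inhomogeneous Fields and the Large-Field Problem}
The problem of finding the true behavior of $\Gamma_m(gA)$ as $g \to \infty$ has been pursued by Fry in a long series of papers; see the review \cite{F1}. For a class of static magnetic fields he found growth of order $g^2\ln g$ \cite{F2}. For four-dimensional fields he argued in \cite{F3} that the determinant grows faster than any Gaussian in the absence of zero modes, and that zero modes can make it decay. This left open both the asymptotics for a general field and the integrability of the determinant with respect to a Gaussian measure.

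One may try to insert the local value of the field into \eqref{EH}. Gravejat, Lewin and S\'er\'e \cite{GLS} justified this for static, purely magnetic, slowly varying fields, with a fixed Pauli-Villars regularization. Morellini \cite{Mo} studies that regularized model at positive temperature. The slowly varying limit involves only times $t$ of order $1/g$ in \eqref{gamma}, and at such times the heat kernel is described by Bismut's proof \cite{Bi} of Demailly's Morse inequalities \cite{De}.

At fixed mass, however, the leading term comes from the whole range $1/g \ll t \lesssim 1/m^2$. One must then control spectrum far below the spacing of the Landau levels. Such control is known on compact manifolds when the field is everywhere nondegenerate \cite{MM}, but here $\int E\cdot B = 0$, so the field always degenerates somewhere. The local approximation can indeed fail at long times: Dunne, Huet, Hur and Min \cite{DHHM} found numerically that it does so as $m \to 0$ with the field held fixed.

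\subsection{Main Results}
Our main theorem solves the large-field problem for all Schwartz potentials. It makes no assumption on symmetry, on zero modes, or on the set where the field degenerates.

\begin{theorem}[Large-Field Asymptotics]
\label{thm.main}
Let $m_0 > 0$ and let $\mathcal{B}$ be a bounded subset of $\mathcal{S}$. There is a constant $C$ such that, for all $A \in \mathcal{B}$, $g \geq 1$ and $m \geq m_0$,
\begin{gather}
\left|\Gamma_m(gA) - \int_{\R^4}\mathcal{L}_m(gF(x))\,dx\right| \leq Cg^{2 - 1/100}.
\label{main1}
\end{gather}
In particular, for fixed $m$ and uniformly on $\mathcal{B}$,
\begin{gather}
\Gamma_m(gA) = \Lambda(A)\,g^2\ln g + c_m(A)\,g^2 + O(g^{2 - 1/100}),
\label{main2}\\
\Lambda(A) = \frac{1}{24\pi^2}\int_{\R^4}\left(E^2 + B^2 - 3|E\cdot B|\right)dx.
\end{gather}
The coefficient $c_m$ is given by \eqref{cm} and is bounded on $\mathcal{B}$.
\end{theorem}

We have not tried to optimize the exponent $1/100$. The second theorem holds for fields of every size and shape, and no derivative of the field appears in it outside $\Pi_m$.

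\begin{theorem}[Nonperturbative Bounds]
\label{thm.bounds}
There is a universal constant $C$ such that, for all $m > 0$ and all $A \in \mathcal{S}$ with $F \neq 0$,
\begin{gather}
|\Gamma_m(A) - \Pi_m(A)| \leq C\int_{\R^4}|F|^2\ln\left(1 + \frac{|F|}{m^2}\right)dx,
\label{bound1}\\
\Gamma_m(A) \leq \Pi_m(A) + \frac{\|F\|_2^2}{24\pi^2}\ln\left(1 + \frac{C\|F\|_3^3}{m^2\|F\|_2^2}\right).
\label{bound2}
\end{gather}
\end{theorem}

The next corollary shows that the logarithm in \eqref{bound1} is needed on both sides, and that the constant $1/(24\pi^2)$ in \eqref{bound2} is optimal.

\begin{corollary}[Growth and Decay without Zero Modes]
\label{cor.signs}
Among $A \in C_0^\infty$ with $F \neq 0$, the ratio $24\pi^2\Lambda(A)/\|F\|_2^2$ has maximum $1$ and infimum $-1/2$. For each such $A$, the kernel of $D_{gA}$ is trivial for all real $g$ outside a discrete set.
\end{corollary}

Thus the determinant can decay faster than any Gaussian without a single zero mode, so the alternative proposed in \cite{F3} does not hold for general fields. These directions of decay do not make the determinant integrable.

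\begin{corollary}[Non-integrability]
\label{cor.gauss}
Let $\mu$ be a centered Gaussian measure on $\mathcal{S}$ whose support contains a potential with $\Lambda > 0$. Then $\int e^{\Gamma_m(gA)}\,d\mu(A) = \infty$ for all $g, m > 0$. The hypothesis holds, in particular, if the support contains $C_0^\infty(\Omega; \R^4)$ for some nonempty open set $\Omega$.
\end{corollary}

Since \eqref{main1} is uniform in the mass, it also gives the Euler-Heisenberg action for slowly varying four-dimensional fields, with no regularization.

\begin{corollary}[Slowly Varying Fields]
\label{cor.slow}
Let $A \in \mathcal{S}$, $m > 0$ and $A_\varepsilon(x) = \varepsilon^{-1}A(\varepsilon x)$. Then $\varepsilon^4\,\Gamma_m(A_\varepsilon) \to \int\mathcal{L}_m(F(x))\,dx$ as $\varepsilon \to 0$.
\end{corollary}

Finally, with a regulator field of mass $M$ we can find the exact threshold of stability.

\begin{corollary}[Stability up to the Landau Pole]
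\label{cor.landau}
Let $M > m > 0$ and $g > 0$. The action
\begin{gather}
\mathcal{A}(A) = \tfrac12\|F\|_2^2 - \Gamma_m(gA) + \Gamma_M(gA)
\end{gather}
is nonnegative on $\mathcal{S}$ if $g^2\ln(M^2/m^2) \leq 12\pi^2$, and is unbounded below otherwise.
\end{corollary}

\subsection{The Strategy of Proof and the Origin of the Tools}
The underlying idea comes from the proof of Hardy-Lieb-Thirring inequalities for fractional Pauli operators by Bley and Fournais \cite{BF}. They write a nonlocal function of the Pauli operator as an integral of resolvents, and split the integral at an energy set by the field. Below that energy they use only the positivity of the Pauli operator. Above it they use the resolvent identity and diamagnetism. In this way they remove first the spin and then the field, at a cost that involves only an $L^r$ norm of the field.

We apply this scheme to the logarithm, and we keep their names, Estimates I and II, for the two steps. Two changes are needed. We must estimate traces rather than expectation values, and the $L^2$ norm of the field is scale invariant in four dimensions, so it no longer sets an energy. We therefore split pointwise, according to whether $|F(x)|$ is smaller or larger than the resolvent parameter, and we use the Cwikel-Lieb-Rozenblum bound in place of Sobolev's inequality. This proves \eqref{bound1} and controls the renormalization uniformly in the field. A separation of the determinant into orbital and spin parts also appears in \cite{F2, F3}.

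For Theorem \ref{thm.main}, these estimates dispose of very short and very long times. At times close to $1/g$ we freeze the field, as in \cite{Bi, GLS}. At the end of that range the heat kernel has, at each point, essentially one chirality, with density $g^2|E\cdot B|/(4\pi^2)$. Afterwards the two chiral densities decrease. Their difference obeys a continuity equation whose current is controlled by their geometric mean, which is small. Hence the integrated density stays almost constant, and this produces the term $|E\cdot B|$.

The sharp constants in \eqref{bound2} and Corollary \ref{cor.landau} come from the inequality $Z_A(t) \geq 0$. It is a case of the paramagnetic conjecture of Hogreve, Schrader and Seiler \cite{HSS}, which is false when general scalar potentials are allowed \cite{AS}. We prove it by an index argument, in the spirit of Vafa and Witten \cite{VW}.

\subsection{The Structure of the Article}
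Section \ref{sec.estimates} contains Estimates I and II. Section \ref{sec.local} contains the local analysis of the heat kernel and the paramagnetic inequality. The results above are proved in Section \ref{sec.proofs}. Two explicit computations are left to the appendix.

\section{Main Estimates}
\label{sec.estimates}
In this section $A \in \mathcal{S}$, and all constants are universal. From \eqref{pauli},
\begin{gather}
\tr W = 0, \qquad \tr W(x)W(y) = 4\sum_{\mu < \nu}F_{\mu\nu}(x)F_{\mu\nu}(y), \qquad \|W(x)\| \leq \sqrt2\,|F(x)|.
\label{W}
\end{gather}
Errors will be measured by
\begin{gather}
N(u) = \min(u^2, u^3), \qquad \mathcal{N}(t) = t^{-2}\int N(t|F|)\,dx = \int|F|^2\min(1, t|F|)\,dx.
\end{gather}

We use three standard facts about magnetic Schr\"odinger operators \cite{L, Si}. The first is diamagnetism: the kernels of $e^{-tp_A^2}$ and $(p_A^2 + \lambda)^{-n}$ are bounded in modulus by those with $A = 0$. The second is the CLR bound: $p_A^2 + V$ has at most $C\int V_-^2$ negative eigenvalues on $L^2(\R^4)$. The third is the Feynman-Kac-It\^o formula, which, applied to the Dyson series in $W$, gives
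\begin{gather}
\rho_A(x, t) = (4\pi t)^{-2}\,\Ex\left[e^{-i\Phi_x}\tr U_x\right], \qquad \Phi_x = \int_0^tA(x + \omega_s)\circ d\omega_s,
\label{FK}\\
U_x = \sum_{n \geq 0}\int_{0 < s_1 < \cdots < s_n < t}W(x + \omega_{s_1})\cdots W(x + \omega_{s_n})\,ds.\nonumber
\end{gather}
Here $\omega$ is the Brownian bridge for the generator $\Delta$, with $\omega_0 = \omega_t = 0$, and $\Phi_x$ is a Stratonovich integral.

The term $n = 1$ of $U_x$ is traceless. Let $V_x$ be the trace of the term $n = 2$. Time reversal changes the sign of $\Phi_x$, so $\Ex e^{-i\Phi_x} = \Ex\cos\Phi_x$. Hence $Z_A = S_A + T_A$, where
\begin{gather}
S_A(t) = (4\pi t)^{-2}\int\Ex\left[4(\cos\Phi_x - 1) + e^{-i\Phi_x}V_x\right]dx
\end{gather}
and $T_A$ collects the terms $n \geq 3$. The quadratic part of $S_A$ is
\begin{align}
Y_A(t) &= (4\pi t)^{-2}\int\Ex\left[-2\Phi_x^2 + V_x\right]dx\nonumber\\
&= \frac{1}{2\pi^2}\int|\widehat{F}(\xi)|^2\int_0^1z(1 - z)e^{-z(1 - z)t\xi^2}\,dz\,d\xi.
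\label{Y}
\end{align}
The second equality is checked in the appendix. It implies
\begin{gather}
0 \leq \frac{\|F\|_2^2}{12\pi^2} - Y_A(t) \leq Ct\|\nabla F\|_2^2.
\label{Ybound}
\end{gather}
It also shows that replacing $Z_A$ by $Y_A$ in \eqref{gamma} gives \eqref{pi}.

\begin{theorem}[Estimate I: Removal of the Spin]
\label{thm.I}
For all $t, \lambda > 0$,
\begin{gather}
|T_A(t)| \leq Ct\|F\|_3^3, \qquad \left|\lambda\int_0^\infty e^{-\lambda t}T_A(t)\,dt\right| \leq C\mathcal{N}(1/\lambda).
\end{gather}
\end{theorem}
\begin{proof}
The terms $n \geq 3$ of the Dyson series add up to the operator
\begin{gather}
X(t) = \int_{s_0 + \cdots + s_3 = t}e^{-s_0D_A^2}\,We^{-s_1p_A^2}\,We^{-s_2p_A^2}\,We^{-s_3p_A^2}\,ds_1\,ds_2\,ds_3,
\end{gather}
whose kernel is continuous. By diamagnetism, the Hilbert-Schmidt norm of $fe^{-sp_A^2}$ is at most $Cs^{-1}\|f\|_2$. Its operator norm is at most $\|f\|_\infty$. By interpolation, the Schatten 3-norm of $We^{-sp_A^2}$ is at most $Cs^{-2/3}\|F\|_3$. Since $D_A^2 \geq 0$, H\"older's inequality bounds the trace norm of $X(t)$ by $Ct\|F\|_3^3$. Thus $T_A(t) = \Tr X(t)$, and the first estimate follows.

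For the second, put
\begin{gather}
R = (p_A^2 + \lambda)^{-1}, \qquad K = R^{1/2}WR^{1/2}, \qquad L = \lambda R.
\end{gather}
The operator $K$ is compact and self-adjoint, and $0 < L \leq 1$. The positivity of $D_A^2$ says that
\begin{gather}
1 - K = R^{1/2}(D_A^2 + \lambda)R^{1/2} \geq L.
\label{positivity}
\end{gather}
Let $\kappa_j$ be the nonzero eigenvalues of $K$, with orthonormal eigenvectors $\varphi_j$, and let $\ell_j = (\varphi_j, L\varphi_j)$. By \eqref{positivity}, $0 < \ell_j \leq 1 - \kappa_j$. In particular $1 - K$ is invertible.

By the Birman-Schwinger principle, the number of $j$ with $\pm\kappa_j > \sigma > 0$ is the number of negative eigenvalues of $p_A^2 + \lambda \mp W/\sigma$. The CLR bound and \eqref{W} give
\begin{gather}
\#\{j : |\kappa_j| > \sigma\} \leq C\sigma^{-2}\int_{\sqrt2|F| > \sigma\lambda}|F|^2\,dx.
\end{gather}
Multiplying by $3\sigma^2$ and integrating over $0 < \sigma < 1$, we obtain
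\begin{gather}
\sum_j\min(1, |\kappa_j|^3) \leq C\mathcal{N}(1/\lambda).
\label{cubes}
\end{gather}

The Laplace transform of $X$ converges in trace norm and equals $R^{1/2}(1 - K)^{-1}K^3R^{1/2}$. Therefore
\begin{gather}
\lambda\int_0^\infty e^{-\lambda t}T_A(t)\,dt = \sum_j\frac{\ell_j\kappa_j^3}{1 - \kappa_j}.
\end{gather}
A term with $|\kappa_j| \leq 1$ has modulus at most $|\kappa_j|^3$, so these terms are covered by \eqref{cubes}. Every other term has $\kappa_j < -1$ and modulus at most $\ell_j\kappa_j^2$. Let $P$ be the projection onto the corresponding eigenvectors. Write $K = K_< + K_>$ by restricting $W$ to the sets $\{|F| \leq \lambda\}$ and $\{|F| > \lambda\}$. Then $\|K_<\| \leq \sqrt2$, and
\begin{gather}
\sum_{\kappa_j < -1}\ell_j\kappa_j^2 = \|L^{1/2}KP\|_{\rm HS}^2 \leq 4\Tr P + 2\|L^{1/2}K_>\|_{\rm HS}^2.
\end{gather}
Again $\Tr P$ is covered by \eqref{cubes}. Let $f = |F|1_{\{|F| > \lambda\}}$, and let $G_n$ be the kernel of $(-\Delta + \lambda)^{-n}$. By diamagnetism, Young's inequality and Plancherel's theorem,
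\begin{align}
\|L^{1/2}K_>\|_{\rm HS}^2 &\leq 4\lambda\iint f(x)\,(G_1G_2)(x - y)\,f(y)\,dx\,dy\nonumber\\
&\leq C\|f\|_2^2\int_{\R^4}\frac{\lambda\,d\xi}{(\xi^2 + \lambda)^3} \leq C\mathcal{N}(1/\lambda).
\end{align}
This completes the proof.
\end{proof}

To remove the field we need a bound on the flux $\Phi_x$ that involves no derivative of $F$. We use the radial gauge centered at $x$,
\begin{gather}
a_x(r)_\nu = \sum_\mu\int_0^1s\,r_\mu F_{\mu\nu}(x + sr)\,ds, \qquad A(x + r) - a_x(r) = \nabla_r\int_0^1A(x + sr)\cdot r\,ds,
\label{radial}
\end{gather}
together with the forward-backward decomposition of Lyons and Zheng \cite{LZ}.

\begin{lemma}[Flux through a Brownian Loop]
\label{lem.flux}
For all $t > 0$, $\int\Ex\,N(|\Phi_x|)\,dx \leq Ct^2\mathcal{N}(t)$.
\end{lemma}
\begin{proof}
The path is closed, so $\Phi_x = \int_0^ta_x(\omega_s)\circ d\omega_s$. A Stratonovich integral is the mean of the limits of the left and right Riemann sums. Hence
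\begin{gather}
\Phi_x = \tfrac12\left(I_x(\omega) - I_x(\widetilde\omega)\right), \qquad I_x(\omega) = \int_0^ta_x(\omega_s)\cdot d\omega_s,
\end{gather}
where $I_x$ is an It\^o integral and $\widetilde\omega_s = \omega_{t - s}$ is again a Brownian bridge. It suffices to estimate $I_x$.

We have $d\omega_s = \sqrt2\,d\beta_s - \omega_s\,ds/(t - s)$ for a standard Brownian motion $\beta$. The drift does not contribute, because $r\cdot a_x(r) = 0$. So $I_x = \sqrt2\int_0^ta_x(\omega_s)\cdot d\beta_s$. This expression is linear in $F$ and makes sense for every bounded Borel two-form, closed or not. Minkowski's inequality gives $\int|a_x(r)|^q\,dx \leq |r|^q\|F\|_q^q$. For $q = 2, 3$, the Burkholder-Davis-Gundy inequality then yields
\begin{gather}
\int\Ex|I_x|^q\,dx \leq Ct^{q/2 - 1}\|F\|_q^q\int_0^t\Ex|\omega_s|^q\,ds \leq Ct^q\|F\|_q^q.
\end{gather}
Apply this with $q = 3$ to $F1_{\{t|F| \leq 1\}}$ and with $q = 2$ to $F1_{\{t|F| > 1\}}$. The lemma follows, since $N(|u + v|) \leq 8(|u|^3 + v^2)$.
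\end{proof}

\begin{theorem}[Estimate II: Removal of the Field]
\label{thm.II}
For all $t > 0$, $|S_A(t) - Y_A(t)| \leq C\mathcal{N}(t)$.
\end{theorem}
\begin{proof}
We have
\begin{gather}
S_A(t) - Y_A(t) = (4\pi t)^{-2}\int\Ex\left[4\left(\cos\Phi_x - 1 + \tfrac12\Phi_x^2\right) + (e^{-i\Phi_x} - 1)V_x\right]dx.
\end{gather}
The first term in the brackets lies between $0$ and $4N(|\Phi_x|)$. For the second, note that
$\min(1, u)\,vw \leq N(\max(u, v, w)) \leq N(u) + N(v) + N(w)$ for $u, v, w \geq 0$. With \eqref{W}, this bounds $|e^{-i\Phi_x} - 1||V_x|$ by
\begin{gather}
\frac{8}{t^2}\iint_{0 < s < s' < t}\Big(N(|\Phi_x|) + N(t|F(x + \omega_s)|) + N(t|F(x + \omega_{s'})|)\Big)\,ds\,ds'.
\end{gather}
Now take the expectation, integrate over $x$, and apply Lemma \ref{lem.flux}.
\end{proof}

The function $\mathcal{N}$ is concave and $\mathcal{N}(t) \leq t\|F\|_3^3$. By Jensen's inequality, $\lambda\int_0^\infty e^{-\lambda t}\mathcal{N}(t)\,dt \leq \mathcal{N}(1/\lambda)$. Adding the two estimates therefore gives the following.

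\begin{theorem}[Comparison with the Quadratic Term]
\label{thm.comparison}
For all $t, \lambda > 0$,
\begin{gather}
|Z_A(t) - Y_A(t)| \leq Ct\|F\|_3^3,
\label{cubic}\\
\left|\lambda\int_0^\infty e^{-\lambda t}\left(Z_A(t) - Y_A(t)\right)dt\right| \leq C\int|F|^2\min(1, |F|/\lambda)\,dx.
\label{resolvent}
\end{gather}
\end{theorem}

By \eqref{cubic} and \eqref{Ybound}, the integral \eqref{gamma} converges absolutely. Together with \eqref{FK} and dominated convergence, these bounds also show that $\Gamma_m$ is continuous on $\mathcal{S}$.

\section{The Local Analysis and an Estimate on the Trace}
\label{sec.local}
Let $\gamma_5 = -\gamma_1\gamma_2\gamma_3\gamma_4$ and $P_\pm = (1 \pm \gamma_5)/2$. The Hermitian involution $\gamma_5$ anticommutes with $D_A$. The chiral densities are
\begin{gather}
\rho_A^\pm(y, t) = \tr P_\pm e^{-tD_A^2}(y, y) = \big\|e^{-tD_A^2/2}(\cdot, y)P_\pm\big\|^2,
\label{chiral}
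\end{gather}
where $\|u\|^2 = \int\tr u^*u$ for matrix-valued functions. They are nonnegative and add up to $\rho_A$. They decrease in $t$, because $D_A^2 \geq 0$.

Take a constant field $G$, in the normal form of the introduction and in the radial gauge centered at $0$. Mehler's formula gives its heat kernel between $r = (r', r'') \in \R^2\times\R^2$ and $0$:
\begin{gather}
u_G(t, r) = \frac{ab\;e^{t(a\Sigma_1 + b\Sigma_2)}}{16\pi^2\sinh(at)\sinh(bt)}\exp\left(-\frac{a\coth(at)}{4}|r'|^2 - \frac{b\coth(bt)}{4}|r''|^2\right).
\label{mehler}
\end{gather}
Here $\Sigma_1 = -i\gamma_1\gamma_2$ and $\Sigma_2 = -i\gamma_3\gamma_4$ are commuting involutions with product $\gamma_5$. The chiral densities are therefore $k^\pm = k/2 \pm ab/(8\pi^2)$. Since $\max(|a|, 1/t) \leq a\coth(at) \leq |a| + 1/t$,
\begin{gather}
0 \leq k^\pm(G, t) - \frac{(ab)_\pm}{4\pi^2} \leq C\left(\frac{|G|}{t} + \frac{1}{t^2}\right),
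\label{klarge}
\end{gather}
where $u_\pm = \max(0, \pm u)$. We write $\langle y\rangle = (1 + y^2)^{1/2}$. The point of the next estimate is that the error grows only polynomially in $gt$.

\begin{theorem}[Freezing the Field]
\label{thm.freeze}
Let $\mathcal{B} \subset \mathcal{S}$ be bounded and $n \geq 1$. There is a constant $C_n$ such that, for all $A \in \mathcal{B}$, $g \geq 1$, $t > 0$ and $y \in \R^4$,
\begin{gather}
\left|\rho_{gA}^\pm(y, t) - k^\pm(gF(y), t)\right| \leq C_n\langle y\rangle^{-n}(1 + t)^{n + 1}\,g\,t^{-1/2}(1 + gt)^7.
\end{gather}
\end{theorem}
\begin{proof}
By \eqref{radial}, a translation and a gauge transformation turn $D_{gA}$ into $D = \gamma\cdot(-i\nabla - ga_y)$ and the point $y$ into $0$. Let $u(t) = e^{-tD^2}(\cdot, 0)$. Let $D_G$ be the Dirac operator of the constant field $G = gF(y)$ in the radial gauge. Then $D = D_G - v$, where $v$ is multiplication by a matrix satisfying
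\begin{gather}
\|v(r)\| \leq Cg|r|^2\sup_{0 \leq s \leq 1}|\nabla F(y + sr)| \leq C_n\,g\langle y\rangle^{-n}\langle r\rangle^n|r|^2.
\end{gather}
From \eqref{mehler}, $|G| \leq Cg$ and $ae^{|a|s}/\sinh(as) \leq 2|a| + 1/s$, we have the pointwise bounds
\begin{gather}
\|u_G(s, r)\| \leq \frac{C(1 + gs)^2}{s^2}e^{-r^2/4s}, \qquad \|D_Gu_G(s, r)\| \leq \frac{C(1 + gs)^3}{s^3}|r|e^{-r^2/4s}.
\end{gather}
Put $d = g\langle y\rangle^{-n}(1 + t)^{n/2}(1 + gt)^3$. Integrating over $r \in \R^4$ gives, for $s \leq t$,
\begin{gather}
\|vu_G(s)\| \leq C_nd, \qquad \|vD_Gu_G(s)\| \leq C_nd\,s^{-1/2}.
\end{gather}

Since $D^2 - D_G^2 = -Dv - vD_G$, we have for $0 < s < t$
\begin{gather}
\frac{d}{ds}\,e^{-(t - s)D^2}u_G(s) = -e^{-(t - s)D^2}(Dv + vD_G)u_G(s).
\end{gather}
As $s \to 0$, $u_G(s)$ is an approximate identity, so $e^{-(t - s)D^2}u_G(s) \to u(t)$ in the sense of distributions. The spectral theorem gives $\|e^{-sD^2}\| \leq 1$ and $\|De^{-sD^2}\| \leq s^{-1/2}$. Hence
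\begin{gather}
\|u(t) - u_G(t)\| \leq C_nd\int_0^t\left((t - s)^{-1/2} + s^{-1/2}\right)ds \leq C_nd\,t^{1/2}.
\end{gather}
Moreover, $\|u_G(t)\| = k(G, 2t)^{1/2} \leq C(1 + gt)/t$. By \eqref{chiral}, the densities at time $2t$ differ by at most $C_n\left(d\,t^{-1/2}(1 + gt) + d^2t\right)$. The claim follows, because $g^2t \leq g(1 + gt)$ and $t^{1/2} \leq 1 + t$.
\end{proof}

The identity in the next lemma is the usual conservation law for the axial current. We shall need it together with the bound on that current.

\begin{lemma}[Transport of Chirality]
\label{lem.current}
There is a smooth vector field $j$ such that $\partial_t(\rho_A^+ - \rho_A^-) = \nabla\cdot j$ and, with a universal constant $C$,
\begin{gather}
|j(y, t)| \leq Ct^{-1/2}\left(\rho_A^+(y, t/2)\,\rho_A^-(y, t/2)\right)^{1/2}.
\end{gather}
\end{lemma}
\begin{proof}
Let $H(x, y)$ be the smooth kernel of $H = D_Ae^{-tD_A^2}$. With summation over $\mu$, and using $\gamma_\mu\gamma_5 = -\gamma_5\gamma_\mu$,
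\begin{align}
\tr\gamma_5(D_AH)(x, y) &= \tr\gamma_5\gamma_\mu\left(-i\partial_{x_\mu} - A_\mu(x)\right)H(x, y),\\
\tr\gamma_5(HD_A)(x, y) &= \tr\gamma_5\gamma_\mu\left(-i\partial_{y_\mu} + A_\mu(y)\right)H(x, y).
\end{align}
At $x = y$ both left sides equal $-\partial_t(\rho_A^+ - \rho_A^-)$. Adding them proves the identity, with $j_\mu(y, t) = \frac{i}{2}\tr\gamma_5\gamma_\mu H(y, y)$.

The matrix $H(y, y)$ is Hermitian and anticommutes with $\gamma_5$, so it is the sum of $P_-H(y, y)P_+$ and its adjoint. With $u(t) = e^{-tD_A^2}(\cdot, y)$,
\begin{gather}
P_-H(y, y)P_+ = \int\big(u(t/4)P_-\big)^*\;D_Ae^{-tD_A^2/2}\,\big(u(t/4)P_+\big)\,dx.
\end{gather}
The bound follows from the Cauchy-Schwarz inequality and \eqref{chiral}.
\end{proof}

The last result of this section uses the supersymmetric harmonic oscillator \cite{Wi}, and H\"older's inequality for heat operators in the way it is used in \cite{JLO}.

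\begin{theorem}[Paramagnetic Inequality]
\label{thm.para}
For all $A \in \mathcal{S}$ and $t > 0$, $Z_A(t) \geq 0$.
\end{theorem}
\begin{proof}
For $\varepsilon > 0$ let $h_A = D_A^2 + \varepsilon^2x^2$. On $L^2(\R^4; \C^4)\otimes\C^4$ consider
\begin{gather}
\mathcal{D}_A = D_A\otimes1 + \varepsilon\sum_\mu x_\mu\gamma_5\otimes\gamma_\mu.
\end{gather}
It anticommutes with $\gamma_5\otimes\gamma_5$, and
\begin{gather}
\mathcal{D}_A^2 = h_A\otimes1 + \varepsilon\sum_\mu J_\mu, \qquad J_\mu = -i\gamma_\mu\gamma_5\otimes\gamma_\mu.
\end{gather}
The $J_\mu$ are commuting Hermitian involutions on $\C^{16}$. Every nonempty product of distinct $J_\mu$ is traceless, so their sixteen joint eigenspaces are one-dimensional. The lowest eigenvalue of $-\Delta + \varepsilon^2x^2$ is $4\varepsilon$ and is simple. Hence $\mathcal{D}_0$ has a one-dimensional kernel, and its index with respect to $\gamma_5\otimes\gamma_5$ is $\pm1$.

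The operator $\mathcal{D}_0$ has compact resolvent and $\mathcal{D}_A - \mathcal{D}_0$ is bounded, so $\mathcal{D}_A$ has the same index. The nonzero eigenvalues of $\mathcal{D}_A^2$ cancel in the graded trace, which gives the McKean-Singer identity
\begin{gather}
\left|\Tr\,(\gamma_5\otimes\gamma_5)\,e^{-t\mathcal{D}_A^2}\right| = 1.
\end{gather}

Expand the exponential in its Dyson series in $\varepsilon\sum J_\mu$. The word $\mu_1\cdots\mu_n$ contributes $(-\varepsilon)^n\tr(\gamma_5\gamma_{\mu_1}\cdots\gamma_{\mu_n})$ times
\begin{gather}
\int_{s_0 + \cdots + s_n = t}\Tr\left[\gamma_5e^{-s_0h_A}(-i\gamma_{\mu_1}\gamma_5)e^{-s_1h_A}\cdots(-i\gamma_{\mu_n}\gamma_5)e^{-s_nh_A}\right]ds.
\end{gather}
By H\"older's inequality this integral has modulus at most $(t^n/n!)\Tr e^{-th_A}$. The matrix trace vanishes unless each of the four indices occurs an odd number of times, and then it has modulus 4. The exponential generating function of such words is $\sinh^4$. Thus $1 \leq 4\sinh^4(\varepsilon t)\Tr e^{-th_A}$, that is,
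\begin{gather}
\Tr e^{-th_A} \geq \frac{4}{(2\sinh\varepsilon t)^4} = \Tr e^{-th_0}.
\end{gather}
By the Feynman-Kac-It\^o formula this means
\begin{gather}
\int\Ex\left[e^{-\varepsilon^2\int_0^t|x + \omega_s|^2ds}\left(\operatorname{Re}(e^{-i\Phi_x}\tr U_x) - 4\right)\right]dx \geq 0.
\end{gather}
The integrand is dominated by $2\Phi_x^2 + 4e^{t\|W\|_\infty}\int_0^t\|W(x + \omega_s)\|\,ds$, which is integrable in $x$ and $\omega$. Letting $\varepsilon \to 0$ proves the theorem.
\end{proof}

\section{Bounds and Asymptotics for the Determinant}
\label{sec.proofs}
\begin{proof}[Proof of Theorem \ref{thm.bounds}]
Write $e^{-tm^2}/t = \int_{m^2}^\infty e^{-\lambda t}\,d\lambda$. By \eqref{cubic} we may exchange the integrals:
\begin{gather}
\Gamma_m(A) - \Pi_m(A) = \frac12\int_{m^2}^\infty\left[\lambda\int_0^\infty e^{-\lambda t}\left(Y_A(t) - Z_A(t)\right)dt\right]\frac{d\lambda}{\lambda}.
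\label{representation}
\end{gather}
For $u \geq 0$, direct integration gives
\begin{gather}
\int_{m^2}^\infty\min(1, u/\lambda)\,\frac{d\lambda}{\lambda} \leq \ln(1 + 3u/m^2) \leq 3\ln(1 + u/m^2).
\label{log}
\end{gather}
So \eqref{bound1} follows from \eqref{resolvent}. By Theorem \ref{thm.para}, \eqref{Ybound} and \eqref{cubic}, the bracket in \eqref{representation} is at most
\begin{gather}
\min\left(\frac{\|F\|_2^2}{12\pi^2}, \frac{C\|F\|_3^3}{\lambda}\right).
\end{gather}
The first inequality in \eqref{log} now gives \eqref{bound2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Constants may now depend on $\mathcal{B}$ and $m_0$. We abbreviate $\rho^\pm = \rho_{gA}^\pm(y, t)$ and $k^\pm = k^\pm(gF(y), t)$, and similarly for $\rho$ and $k$. The left side of \eqref{main1} is at most
\begin{gather}
\frac12\int_0^\infty|\mathcal{E}(t)|\,e^{-tm_0^2}\,\frac{dt}{t}, \qquad \mathcal{E}(t) = \int_{\R^4}(\rho - k)\,dy.
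\label{error}
\end{gather}
By \eqref{cubic}, \eqref{Ybound} and the elementary bound \eqref{phismall} in the appendix,
\begin{gather}
|\mathcal{E}(t)| \leq Cg^3t \qquad\text{for all } t > 0.
\label{crude}
\end{gather}
This proves \eqref{main1} for bounded $g$, so we may take $g$ large. Put
\begin{gather}
\eta = g^{-1/15}, \qquad t_0 = \frac{\eta}{g}, \qquad t_1 = \frac{1}{\eta g}, \qquad t_2 = (\ln g)^2, \qquad w(y) = \langle y\rangle^{-5}.
\end{gather}

\emph{Times outside $[t_0, t_2]$.} By \eqref{crude}, these contribute to \eqref{error} at most $Cg^3t_0 + Cg^3e^{-m_0^2t_2} \leq Cg^2\eta$.

\emph{Times in $[t_0, t_1]$.} Here $t \leq 1$ and $gt^{-1/2}(1 + gt)^7 \leq Cg^{3/2}\eta^{-13/2} = Cg^2\eta$. Theorem \ref{thm.freeze} with $n = 5$ gives
\begin{gather}
|\rho^\pm - k^\pm| \leq Cg^2\eta\,w(y).
\label{middle}
\end{gather}
Since $w$ is integrable, these times contribute at most $Cg^2\eta\ln g$.

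\emph{Times in $[t_1, t_2]$.} Let $\Omega$ be the ball $|y| \leq \eta^{-1/5} = g^{1/75}$. Its radius is a positive power of $g$, while $t_2$ is logarithmic. Theorem \ref{thm.freeze} with a large fixed $n$ therefore gives
\begin{gather}
\int_{\R^4\setminus\Omega}|\rho - k|\,dy \leq C.
\label{outside}
\end{gather}
Let $Q = E\cdot B/(4\pi^2)$. On $\Omega$ we have $\eta \leq Cw$, and everywhere $|F| + |Q| \leq Cw$. Hence, for $y \in \Omega$ and all $t \geq t_1/2$,
\begin{gather}
0 \leq k^\pm - g^2Q_\pm \leq Cg^2\eta w, \qquad \rho^\pm \leq g^2Q_\pm + Cg^2\eta w.
\label{late}
\end{gather}
The first statement follows from \eqref{klarge}. The second follows from the first and \eqref{middle} at time $t_1/2$, because $\rho^\pm$ decreases in $t$. In particular,
\begin{gather}
\int_\Omega(\rho - k)\,dy \leq Cg^2\eta.
\label{upper}
\end{gather}

It remains to bound this integral from below. Since $Q_+Q_- = 0$, \eqref{late} gives $\rho^+\rho^- \leq Cg^4\eta w^2$ on $\Omega$. By Lemma \ref{lem.current},
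\begin{gather}
|j(y, t)| \leq Cg^2\eta^{1/2}t^{-1/2}w(y) \qquad (y \in \Omega,\ t \geq t_1).
\label{smallcurrent}
\end{gather}
Fix a smooth, odd, nondecreasing function $\psi$ that vanishes on $[0, 1]$ and equals 1 on $[2, \infty)$. Set $\chi = \psi(\eta^{-1/3}Q)$. Then $|\chi| \leq 1$ and $|\nabla\chi| \leq C\eta^{-1/3}$. On the support of $\chi$ we have $Cw \geq \eta^{1/3}$, so this support lies in $\Omega$ for large $g$. Also
\begin{gather}
0 \leq \int(|Q| - \chi Q)\,dy \leq (2\eta^{1/3})^{1/2}\int|Q|^{1/2}\,dy \leq C\eta^{1/6}.
\label{sign}
\end{gather}
Integrate the continuity equation against $\chi$ from $t_1$ to $t$. Using \eqref{middle} at time $t_1$, the identity $k^+ - k^- = g^2Q$, \eqref{smallcurrent} and \eqref{sign}, we find
\begin{align}
\int_\Omega\rho(y, t)\,dy &\geq \int\chi\,(\rho^+ - \rho^-)(y, t)\,dy\nonumber\\
&= \int\chi\,(\rho^+ - \rho^-)(y, t_1)\,dy - \int_{t_1}^t\int\nabla\chi\cdot j(y, s)\,dy\,ds\nonumber\\
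&\geq g^2\int|Q|\,dy - Cg^2\eta^{1/6}(1 + \sqrt t).
\end{align}
By \eqref{late}, $\int_\Omega k \leq g^2\int|Q| + Cg^2\eta$. Together with \eqref{outside} and \eqref{upper}, this shows that $|\mathcal{E}(t)| \leq Cg^2\eta^{1/6}(1 + \sqrt t)$ on $[t_1, t_2]$. These times thus contribute at most $Cg^2\eta^{1/6}\ln g$.

The three contributions add up to at most $Cg^{2 - 1/90}\ln g$, which proves \eqref{main1}. To obtain \eqref{main2}, insert $G = gF(x)$ into the expansion \eqref{EHlarge} of the appendix and integrate over $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.signs}]
Since $|E\cdot B| \leq |F|^2/2$, the ratio lies in $[-1/2, 1]$. If only the component $A_4$ is nonzero, then $B = 0$ and the ratio is 1. Next let
\begin{gather}
A(x) = f(x^2)\,(-x_2, x_1, -x_4, x_3), \qquad f(u) = \min(1, u^{-2}).
\end{gather}
This potential belongs to $H^1(\R^4)$ and is invariant under $U(2)$. At the point $(\sqrt u, 0, 0, 0)$ its field is in normal form, with $a = 2(f + uf')$ and $b = 2f$. Thus $a = b$ for $u < 1$ and $a = -b$ for $u > 1$, so $|E\cdot B| = |F|^2/2$ almost everywhere. Approximating $A$ in $H^1$ by $C_0^\infty$ potentials shows that the infimum is $-1/2$.

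Finally, let $A$ be supported in a ball $\Omega$, and let $\varphi \neq 0$ be in the kernel of $D_{gA}$. Then $\varphi = gD_0^{-1}(\gamma\cdot A)\varphi$, so $1_\Omega\varphi$ is an eigenvector of $1_\Omega D_0^{-1}(\gamma\cdot A)$ with eigenvalue $1/g$. This operator is compact, since its kernel is $O(|x - y|^{-3})$ and has bounded support. Hence such $g$ form a discrete set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.gauss}]
We use three facts about centered Gaussian measures on a separable Fr\'echet space \cite{Bo}. The support is the closure of the Cameron-Martin space $\mathcal{H}$. There is a compact symmetric set $\mathcal{K}$ with $\mu(\mathcal{K}) > 0$. For $h \in \mathcal{H}$, $\mu(h + \mathcal{K}) \geq e^{-\|h\|_{\mathcal{H}}^2/2}\mu(\mathcal{K})$.

Since $\Lambda$ is continuous, there is $h \in \mathcal{H}$ with $\Lambda(h) > 0$. The potentials $h + A'/n$, with $A' \in \mathcal{K}$ and $n \geq 1$, form a bounded set, and they converge to $h$ uniformly in $A'$. By \eqref{main2} with amplitude $gn$, we have $\Gamma_m(gA) \geq \frac12\Lambda(h)g^2n^2\ln n$ on $nh + \mathcal{K}$ for large $n$. The integral is therefore at least
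\begin{gather}
\mu(\mathcal{K})\exp\left(\tfrac12n^2\left(\Lambda(h)g^2\ln n - \|h\|_{\mathcal{H}}^2\right)\right),
\end{gather}
which tends to infinity. For the last assertion, take a nonzero potential in $C_0^\infty(\Omega; \R^4)$ whose only component is $A_4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.slow}]
Let $g = \varepsilon^{-2}$. A dilation turns $D_{A_\varepsilon}$ into $\varepsilon D_{gA}$, so $\Gamma_m(A_\varepsilon) = \Gamma_{m/\varepsilon}(gA)$. Also $\mathcal{L}_{m/\varepsilon}(gG) = g^2\mathcal{L}_m(G)$. Now apply \eqref{main1} with $m_0 = m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.landau}]
Let $\zeta = 1 - g^2\ln(M^2/m^2)/(12\pi^2)$. By \eqref{gamma},
\begin{gather}
\mathcal{A}(A) = \frac{\zeta}{2}\|F\|_2^2 + \frac12\int_0^\infty Z_{gA}(t)\left(e^{-tm^2} - e^{-tM^2}\right)\frac{dt}{t}.
\end{gather}
If $\zeta \geq 0$, this is nonnegative by Theorem \ref{thm.para}.

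Let $\zeta < 0$. By \eqref{cubic} and \eqref{Y},
\begin{gather}
\mathcal{A}(A) \leq \int\theta(\xi)|\widehat{F}(\xi)|^2\,d\xi + Cg^3m^{-2}\|F\|_3^3,
\label{trial}
\end{gather}
where $\theta$ is bounded and tends to $\zeta/2$ at infinity. Take $A \in C_0^\infty$ with $F \neq 0$. After a dilation the first term in \eqref{trial} is negative. After multiplying $A$ by a small number, the whole right side is some $-c < 0$. For a sum of $n$ translates of this potential, the right side tends to $-nc$ as they move apart, by the Riemann-Lebesgue lemma. Since $n$ is arbitrary, $\mathcal{A}$ is unbounded below.
\end{proof}

\appendix
\section{Appendix}
\subsection{The Quadratic Term}
We verify \eqref{Y}. Write $e_z = e^{-z(1 - z)t\xi^2}$. The increment $\omega_{s'} - \omega_s$ has characteristic function $e_z$, with $z = (s' - s)/t$. By \eqref{W} and the symmetry $e_z = e_{1 - z}$,
\begin{gather}
\int\Ex\,V_x\,dx = 2t^2\int|\widehat{F}|^2\int_0^1e_z\,dz\,d\xi.
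\label{spinpart}
\end{gather}
Next, $-\frac12(4\pi t)^{-2}\int\Ex\,\Phi_x^2\,dx$ is the coefficient of $\varepsilon^2$ in the scalar trace $\Tr(e^{-tp_{\varepsilon A}^2} - e^{-tp^2})$, where $p = -i\nabla$. Let $J = p\cdot A + A\cdot p$. By Duhamel's formula the same coefficient is
\begin{gather}
-\frac{t\|A\|_2^2}{(4\pi t)^2} + \frac{t^2}{2}\int_0^1\Tr\left(Je^{-ztp^2}Je^{-(1 - z)tp^2}\right)dz.
\end{gather}
A Gaussian integration in momentum space evaluates the last trace as
\begin{gather}
(4\pi t)^{-2}\int\left(\frac2t|\widehat{A}|^2 + (1 - 2z)^2|\xi\cdot\widehat{A}|^2\right)e_z\,d\xi.
\end{gather}
Integration by parts gives $\int_0^1e_z\,dz - 1 = -\frac12t\xi^2\int_0^1(1 - 2z)^2e_z\,dz$. Since $|\widehat{F}|^2 = \xi^2|\widehat{A}|^2 - |\xi\cdot\widehat{A}|^2$, we conclude that
\begin{gather}
\int\Ex\,\Phi_x^2\,dx = t^2\int|\widehat{F}|^2\int_0^1(1 - 2z)^2e_z\,dz\,d\xi.
\end{gather}
Together with \eqref{spinpart} and $1 - (1 - 2z)^2 = 4z(1 - z)$, this is \eqref{Y}.

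\subsection{The Euler-Heisenberg Lagrangian at Large Fields}
The expansion $u\coth u = 1 + u^2/3 + O(u^4)$, used for $t|G| \leq 1$, and \eqref{klarge}, used for $t|G| \geq 1$, give
\begin{gather}
|\phi(G, t)| \leq C|G|^2\min(1, t|G|).
\label{phismall}
\end{gather}
Put
\begin{gather}
\phi_\infty(G) = \frac{|G|^2 - 3|ab|}{12\pi^2}, \qquad \widetilde\phi(G, t) = \phi(G, t) - \phi_\infty(G)\left(1 - e^{-t|G|}\right).
\end{gather}
By \eqref{phismall} and \eqref{klarge}, $|\widetilde\phi(G, t)| \leq C|G|^2\min\left(t|G|, (t|G|)^{-1}\right)$. Hence $h(G) = \frac12\int_0^\infty\widetilde\phi(G, t)\,dt/t$ is homogeneous of degree 2 and bounded by $C|G|^2$. Frullani's integral gives
\begin{gather}
\mathcal{L}_m(G) = \frac{\phi_\infty(G)}{2}\ln\left(1 + \frac{|G|}{m^2}\right) + \frac12\int_0^\infty\widetilde\phi(G, t)e^{-tm^2}\,\frac{dt}{t}.
\end{gather}
Both $\ln(1 + u)$ and $1 - e^{-u}$ are at most $\sqrt u$ for $u \geq 0$. Therefore, for all $G$ and $m$,
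\begin{gather}
\left|\mathcal{L}_m(G) - \frac{\phi_\infty(G)}{2}\ln\frac{|G|}{m^2} - h(G)\right| \leq Cm|G|^{3/2}.
\label{EHlarge}
\end{gather}
The second coefficient in \eqref{main2} is thus
\begin{gather}
c_m(A) = \int_{\R^4}\left(\frac{|F|^2 - 3|E\cdot B|}{24\pi^2}\ln\frac{|F|}{m^2} + h(F)\right)dx.
\label{cm}
\end{gather}

\begin{thebibliography}{99}
\bibitem{AS} J. Avron and B. Simon, A counterexample to the paramagnetic conjecture, Phys. Lett. A 75 (1979).
\bibitem{Bi} J.-M. Bismut, Demailly's asymptotic Morse inequalities: a heat equation proof, J. Funct. Anal. 72 (1987).
\bibitem{BF} G. A. Bley and S. Fournais, Hardy-Lieb-Thirring inequalities for fractional Pauli operators, Commun. Math. Phys. 365 (2019).
\bibitem{Bo} V. I. Bogachev, \emph{Gaussian Measures}, American Mathematical Society, 1998.
\bibitem{BFS} D. Brydges, J. Fr\"ohlich and E. Seiler, On the construction of quantized gauge fields I, Ann. Phys. 121 (1979).
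\bibitem{De} J.-P. Demailly, Champs magn\'etiques et in\'egalit\'es de Morse pour la $d''$-cohomologie, Ann. Inst. Fourier 35 (1985).
\bibitem{DHHM} G. V. Dunne, A. Huet, J. Hur and H. Min, The derivative expansion at small mass for the spinor effective action, Phys. Rev. D 83 (2011).
\bibitem{F1} M. P. Fry, Fermion determinants, Int. J. Mod. Phys. A 17 (2002).
\bibitem{F2} M. P. Fry, Stability of QED, Phys. Rev. D 84 (2011).
\bibitem{F3} M. P. Fry, Nonperturbative quantization of the electroweak model's electrodynamic sector, Phys. Rev. D 91 (2015).
\bibitem{GLS} P. Gravejat, M. Lewin and \'E. S\'er\'e, Derivation of the magnetic Euler-Heisenberg energy, J. Math. Pures Appl. 117 (2018), arXiv:1602.04047.
\bibitem{HE} W. Heisenberg and H. Euler, Folgerungen aus der Diracschen Theorie des Positrons, Z. Phys. 98 (1936).
\bibitem{HSS} H. Hogreve, R. Schrader and R. Seiler, A conjecture on the spinor functional determinant, Nucl. Phys. B 142 (1978).
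\bibitem{JLO} A. Jaffe, A. Lesniewski and K. Osterwalder, Quantum K-theory I: the Chern character, Commun. Math. Phys. 118 (1988).
\bibitem{L} E. H. Lieb, The number of bound states of one-body Schr\"odinger operators and the Weyl problem, Proc. Sympos. Pure Math. 36 (1980).
\bibitem{LZ} T. J. Lyons and W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, Ast\'erisque 157--158 (1988).
\bibitem{MM} X. Ma and G. Marinescu, The spin$^c$ Dirac operator on high tensor powers of a line bundle, Math. Z. 240 (2002).
\bibitem{Mo} U. Morellini, The Pauli-Villars regularised free energy of Dirac's vacuum in purely magnetic fields, arXiv:2404.12733.
\bibitem{Sch} J. Schwinger, On gauge invariance and vacuum polarization, Phys. Rev. 82 (1951).
\bibitem{Se} E. Seiler, \emph{Gauge Theories as a Problem of Constructive Quantum Field Theory and Statistical Mechanics}, Lecture Notes in Physics 159, Springer, 1982.
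\bibitem{Si} B. Simon, \emph{Functional Integration and Quantum Physics}, Academic Press, 1979.
\bibitem{VW} C. Vafa and E. Witten, Eigenvalue inequalities for fermions in gauge theories, Commun. Math. Phys. 95 (1984).
\bibitem{Wi} E. Witten, Supersymmetry and Morse theory, J. Differential Geom. 17 (1982).
\end{thebibliography}

\end{document}
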